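\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{frem}[thm]{Final Remark}

\def\ga{\Gamma}
\def\la{\Lambda}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathcal F}
\def\cd{{\rm cd}\,}
\def\vol{{\rm vol}}
\def\wt{\widetilde}

\title{Tits buildings and the gap in cohomological dimension
for subgroups of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\section{Introduction}

Let $G$ be a connected simple Lie group with trivial center and of real rank $r\geq 2$.
Let $K\subset G$ be a maximal compact subgroup, let $X=G/K$, and let $n=\dim X$.
For a torsion-free discrete subgroup $\ga\subset G$, the manifold $M=\ga\backslash X$ is aspherical.
Hence the cohomological dimension $\cd\ga$ is at most $n$, and it equals $n$ exactly when $M$ is compact.
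In that case $\ga$ is a Poincar\'e duality group, and its subgroups are subject to the following theorem of Strebel \cite{st}.

\begin{thm}\label{strebel}
A subgroup of infinite index in a Poincar\'e duality group of dimension $n$ has cohomological dimension at most $n-1$.
\end{thm}

Ivanov and Ji \cite{ij} used this theorem to show that mapping class groups are not virtual Poincar\'e duality groups:
the Mess subgroups have infinite index, but their dimension does not drop.
They deduced that the curve complex has infinitely generated homology.
The idea behind their paper, which goes back to Borel and Serre \cite{bos}, is that duality in a contractible manifold
converts the high-dimensional cohomology of a group into the low-dimensional homology of a complex at infinity.
The dimensions of subgroups and the topology of that complex therefore constrain each other.

We apply this idea to the following problem.
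{\em How large can $\cd\ga$ be if $\ga$ has infinite index in a cocompact lattice of $G$ or, more generally, has infinite covolume?}

Reductive subgroups suggest the bound $n-r$.
Let $2\leq p\leq q$ and $p+q\geq 5$. The quadratic form
$-\sqrt2(x_1^2+\cdots+x_p^2)+x_{p+1}^2+\cdots+x_{p+q}^2$
over $\Z[\sqrt2]$ defines a cocompact lattice in $SO(p,q)$.
The stabilizer of the last basis vector is a cocompact lattice in $SO(p,q-1)$, and its virtual cohomological dimension is $pq-p=n-r$.
Cocompact lattices of $GL(m-1,\R)\subset SL(m,\R)$ have virtual cohomological dimension $n-r$ as well.

Several upper bounds are known. For subgroups of cocompact lattices, Kazhdan's property (T) rules out homology in degree $n-1$.
Kapovich \cite{ka} bounded the homological dimension of Kleinian groups by the critical exponent,
and Connell, Farb and McReynolds \cite{cfm} found gaps in $Sp(m,1)$ and $F_4^{-20}$.
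The closest work is that of Connell, McReynolds and Wang \cite{cmw}.
They treat Zariski dense groups of infinite covolume in higher rank for which the injectivity radius of $M$ is bounded below.
Using a flow which contracts volumes, they obtain a gap in homological dimension which is a fraction of $r$.
To our knowledge, the bound $n-r$ has remained open. We prove it.

\begin{thm}\label{gap}
Let $\ga\subset G$ be a torsion-free discrete subgroup. Suppose that $\ga\backslash X$ has infinite volume
and that its injectivity radius has a positive lower bound. Then $\cd\ga\leq n-r$.
\end{thm}

Here $\ga$ need not be finitely generated or Zariski dense, and $\cd\ga$ is taken over $\Z$, so all coefficient modules are allowed.
By the examples above, the bound is attained for the groups of types $SL(m,\R)$ and $SO(p,q)$, and hence in every rank.
For Zariski dense subgroups of lattices, the hypothesis on the injectivity radius can be removed.

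\begin{thm}\label{thin}
Let $\ga$ be a torsion-free subgroup of infinite index in a lattice $\la\subset G$.
If $\la$ is cocompact, or if $\ga$ is Zariski dense in the real algebraic group underlying $G$, then $\cd\ga\leq n-r$.
In particular, a cocompact lattice of $G$ does not contain the fundamental group of any closed aspherical manifold
of dimension strictly between $n-r$ and $n$.
\end{thm}

Theorem \ref{gap} implies that a compact subset of $M$ carries no homology of codimension less than $r$.
The same is true in a closed manifold for subsets which occupy a small proportion of the volume.
We write $Z_R$ for the closed $R$-neighborhood of a set $Z$.

\begin{thm}\label{systole}
For every $\varepsilon>0$ there is $c=c(G,\varepsilon)>0$ with the following property.
Let $M=\ga\backslash X$ be closed, with injectivity radius at least $\varepsilon$, and let $Z\subset M$ be a closed subset.
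If $H_j(Z;A)\to H_j(M;A)$ is nonzero for some $j>n-r$ and some local system $A$, then $\vol(Z_1)\geq c\,\vol(M)$.
\end{thm}

\begin{thm}\label{waist}
For every $\varepsilon>0$ there is $c=c(G,\varepsilon)>0$ such that, for $M$ as in Theorem \ref{systole},
every continuous map $M\to\R^r$ has a fiber $Z$ with $\vol(Z_1)\geq c\,\vol(M)$.
\end{thm}

Thus the finite covers of a closed manifold $\ga\backslash X$ have the topological overlap property of Gromov \cite{gr},
uniformly, in all dimensions up to the rank.
Results of this kind for skeleta of quotients of sufficiently thick Bruhat--Tits buildings are due to
Kaufman, Kazhdan and Lubotzky \cite{kkl} and to Evra and Kaufman \cite{ek}.
For manifolds, Bader and Sauer \cite{bs2} derived from property (T) a waist inequality for real analytic maps to $\R^2$,
in which a fiber is measured by its own volume rather than by that of its neighborhood.
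Fr\c{a}czyk and Lowe \cite{fl} obtained systolic and waist inequalities for certain locally symmetric spaces by means of minimal submanifolds.
The rank is also known as a threshold for the vanishing of cohomology with unitary coefficients \cite{bs1}.
That vanishing does not control supports or torsion, and we do not use it.

The groups in Theorem \ref{gap} come with no Borel--Serre boundary, and we use the whole real Tits building of $G$ as the complex at infinity.
This building is $(r-2)$-connected, so the $(r-1)$-skeleton of $M$ can be given a continuous field of directions pointing to it.
We choose the field at random, in such a way that each simplex points to boundedly many chambers.
When a simplex is moved along its geodesic rays for time $t$, it stays close to finitely many flats, so its size is polynomial in $t$.
By the decay of matrix coefficients, each unit piece of it has an exponentially small chance of lying in a given compact set.
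Hence the skeleton can be pushed to infinity, and duality gives Theorem \ref{gap}.

Filling cycles by coning to a random chamber is an idea of Gromov \cite{gr}; see also \cite{lmm}.
Leuzinger and Young \cite{ly} attached generic flats to simplices in order to fill cycles in arithmetic groups while avoiding the cusps,
and Proposition \ref{field} below is a construction of the same kind.
The deduction of Theorem \ref{waist} from an isoperimetric inequality follows Gromov's method \cite{gr}, \cite{dkw}.

\section{Preliminaries}

Throughout, $\ga\subset G$ is discrete and torsion-free, and $M=\ga\backslash X$.
We identify subsets of $M$ and functions on $M$ with their $\ga$-invariant lifts to $X$.
Unless stated otherwise, $C$ denotes a constant which depends only on $G$ and may change from line to line.

Since $G$ is connected, $M$ is orientable. For every $\ga$-module $A$, Poincar\'e duality gives
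\begin{equation}\label{duality}
H^{j}(\ga;A)= H^j(M;A)\cong H^{lf}_{n-j}(M;A),
\end{equation}
where $H^{lf}$ is the homology of locally finite chains.

We next recall some geometry of $X$; see \cite{eb}.
The ideal boundary of $X$ is the underlying set of a spherical building $\Delta$ of dimension $r-1$.
Its closed top-dimensional simplexes are the {\em chambers}. They form the compact manifold $\F=G/P$, where $P$ is a minimal parabolic subgroup.
Two opposite chambers lie in a unique apartment, which depends continuously on the pair.

The stabilizer $K_x$ of a point $x\in X$ is transitive on $\F$. Let $\nu_x$ be the unique $K_x$-invariant probability measure on $\F$.
These measures are smooth and positive, and by homogeneity
\begin{equation}\label{harnack}
\nu_x\leq C\nu_y \quad\text{if } d(x,y)\leq 1 .
\end{equation}
Almost every chamber is opposite to a given one.

Let $\mathfrak a^+\subset\R^r$ be the closed Weyl chamber.
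For $x\in X$ and $c\in\F$, the geodesic rays from $x$ to the points of $c$ form a flat sector isometric to $\mathfrak a^+$.
Denote by $[x,c,a]$ the point of this sector which corresponds to $a\in\mathfrak a^+$.
The distance between asymptotic rays does not increase, and so
\begin{equation}\label{convex}
d([x,c,a],[y,c,b])\leq d(x,y)+|a-b| .
\end{equation}

We need the Solomon--Tits theorem in the following form.

\begin{lem}\label{solomon}
A finite union $\Sigma$ of apartments of $\Delta$ having a common chamber $c$ is $(r-2)$-connected.
\end{lem}

\noindent{\em Proof.} The usual argument (\cite{br}, Chapter IV) applies.
List the chambers of $\Sigma$ by nondecreasing gallery distance from $c$.
Suppose that a face $F$ of a chamber $e$ lies in an earlier chamber.
Then $e$ is not the projection of $c$ to $F$, that is, the unique chamber containing $F$ which is nearest to $c$.
Hence some minimal gallery from $e$ to $c$ starts by crossing a codimension one face of $e$ containing $F$.
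This gallery lies in every apartment containing $c$ and $e$, and hence in $\Sigma$.
So each $e\neq c$ meets the union of the earlier chambers in a nonempty union of codimension one faces.
Thus $\Sigma$ is shellable, and is homotopy equivalent to a bouquet of spheres of dimension $r-1$. $\Box$\\

For $a\in\mathfrak a^+$, define the averaging operator
$$
(P_af)(x)=\int_\F f([x,c,a])\,d\nu_x(c).
$$
It commutes with $G$, and so acts on functions on $M$. By (\ref{harnack}) and (\ref{convex}), for every closed set $S\subset M$,
\begin{equation}\label{move}
P_a1_S(x)\leq C\,P_a1_{S_1}(y)\quad\text{if } d(x,y)\leq 1 .
\end{equation}
If $L^2(M)$ is viewed as the space of $K$-fixed vectors in the representation $\rho$ of $G$ on $L^2(\ga\backslash G)$,
then $\langle P_af,f'\rangle=\langle\rho(\exp a)f,f'\rangle$.

We use the following theorem of Cowling \cite{co}; see Oh \cite{oh} for explicit exponents.
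Since $G$ is simple of rank at least two, there are $C,\kappa>0$, depending only on $G$, such that
$|\langle\rho(\exp a)u,v\rangle|\leq Ce^{-\kappa|a|}$
for every unitary representation $\rho$ without nonzero invariant vectors and all $K$-fixed unit vectors $u,v$. Consequently, for $f\in L^2(M)$,
\begin{equation}\label{decay}
\|P_af\|_2\leq Ce^{-\kappa|a|}\|f\|_2
\end{equation}
if $\vol(M)=\infty$, and also if $\vol(M)<\infty$ and $\int_Mf=0$.

In place of a triangulation of $M$ we use a nerve, whose valence is bounded even where $M$ is thin.
Let $\iota(x)$ be the minimum of $1$ and the injectivity radius at $x$. This function is $1$-Lipschitz.
Choose a maximal set of points $v\in M$ for which the open balls $B(v,\iota(v)/100)$ are disjoint, and put $U_v=B(v,\iota(v)/20)$.
The $U_v$ form a locally finite cover of $M$.
If $U_w$ meets $U_v$, then $\iota(w)\geq\iota(v)/2$ and $U_w\subset B(v,\iota(v)/4)$.
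Comparing volumes, we see that every vertex of the nerve $N$ of this cover lies in at most $C$ simplexes.

The lifts of the $U_v$ are convex balls in $X$. The group $\ga$ acts freely on their nerve $\wt N$, with quotient $N$.
We identify the vertices of $\wt N$ with the centers of these balls.
For each simplex $\sigma$ of $N$, fix a lift $\wt\sigma$ and a vertex $x_\sigma\in X$ of $\wt\sigma$.

A partition of unity gives an equivariant map $\pi:X\to\wt N$.
By convexity there is an equivariant map $q:\wt N\to X$ which sends each barycentric simplex
$\sigma_0\subset\cdots\subset\sigma_j$ into the intersection of the balls belonging to $\sigma_0$. Then
\begin{equation}\label{small}
q(\wt\sigma)\subset B(x_\sigma,1/4).
\end{equation}
The map $q\pi$ is homotopic to the identity along geodesics of length at most $1$.
The map $\pi q$ is equivariantly homotopic to the identity by a homotopy which keeps the above barycentric simplex
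in the closed star of $\sigma_0$, since both maps send it into this contractible set.
So $\pi$ and $q$ descend to mutually inverse proper homotopy equivalences between $M$ and $N$.
We denote by $N'$ and $\wt N'$ the $(r-1)$-skeleta of $N$ and $\wt N$.

Finally, we need a weak form of the Lov\'asz local lemma which is valid for infinite families of events.

\begin{lem}\label{local}
Consider countably many independent random variables and a family of events.
Suppose that each event depends on at most $m$ variables, that each variable is involved in at most $d$ events,
and that each event has probability less than $(2d)^{-m}$.
Then the variables can be given values for which none of the events occurs.
\end{lem}

\noindent{\em Proof.} Fix the variables one at a time, and keep track of the probability of each event with respect to the variables not yet fixed.
By Fubini's theorem and Markov's inequality, the values of the next variable which multiply a given one of these probabilities by more than $2d$
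form a set of measure at most $1/(2d)$. At most $d$ events are affected, so there is a value which does this to none of them.
Each event is affected at most $m$ times.
Once all of its variables are fixed, its probability is $0$ or $1$, and it is less than $1$. $\Box$

\section{Proofs of Theorems \ref{gap}, \ref{thin}, \ref{systole}, and \ref{waist}}

All four proofs depend on the following construction.

\begin{prop}\label{field}
There is $p>0$, depending only on $G$, with the following property.
For each simplex $\sigma$ of $N'$, let $B_\sigma\subset\F$ be a Borel set with $\nu_{x_\sigma}(B_\sigma)\leq p$.
Then there is a continuous $\ga$-equivariant map $\xi:\wt N'\to\Delta$ such that each $\xi(\wt\sigma)$
lies in a finite union of chambers not belonging to $B_\sigma$.
\end{prop}

\noindent{\em Proof.} For the simplexes $\sigma$ of $N'$, choose independent random chambers $c(\wt\sigma)$ with laws $\nu_{x_\sigma}$.
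Extend this choice equivariantly to all simplexes of $\wt N'$.
Distinct faces of one simplex lie in distinct orbits, so their chambers are independent.

For each simplex $\tau$ of $\wt N'$, we define a finite subcomplex $\Delta(\tau)\subset\Delta$ by induction on $\dim\tau$.
If $\tau$ is a vertex, let $\Delta(\tau)=c(\tau)$.
Otherwise, consider all chambers $e$ of the complexes $\Delta(\tau')$, where $\tau'$ runs over the proper faces of $\tau$.
Almost surely $c(\tau)$ is opposite to each $e$, and we let $\Delta(\tau)$ be the union of the apartments determined by the pairs $(c(\tau),e)$.
Then $\Delta(\tau')\subset\Delta(\tau)$ for $\tau'\subset\tau$, and $\Delta(\tau)$ is $(r-2)$-connected by Lemma \ref{solomon}.
The number of its chambers is bounded by a constant $b$ depending only on $G$.

We claim that
\begin{equation}\label{prob}
{\rm Prob}\{\text{some chamber of }\Delta(\wt\sigma)\text{ belongs to }B_\sigma\}\leq C\,\nu_{x_\sigma}(B_\sigma).
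\end{equation}
The complex $\Delta(\wt\sigma)$ is a $G$-equivariant measurable function of the chambers attached to the faces of $\wt\sigma$,
and there are fewer than $2^r$ of these.
By (\ref{harnack}), their joint law is at most $C$ times a product of copies of $\nu_{x_\sigma}$.
For this product law, let $\mu(E)$ be the expected number of chambers of $\Delta(\wt\sigma)$ in a Borel set $E\subset\F$.
Then $\mu$ is a $K_{x_\sigma}$-invariant measure of mass at most $b$. Hence $\mu\leq b\,\nu_{x_\sigma}$, which proves (\ref{prob}).

Let $E_\sigma$ be the union of the event in (\ref{prob}) and the null event that $\Delta(\wt\sigma)$ is undefined.
It depends on fewer than $2^r$ variables, and each variable is involved in at most $C$ of these events.
If $p$ is small enough, Lemma \ref{local} gives a choice of chambers for which no $E_\sigma$ occurs.

Now construct $\xi$ with $\xi(\wt\sigma)\subset\Delta(\wt\sigma)$ by induction over the skeleta, extending equivariantly at each step.
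The extension over a simplex of dimension $j\leq r-1$ exists because $\Delta(\wt\sigma)$ is $(j-1)$-connected. $\Box$\\

Given such a map $\xi$, let $\Phi(u,t)$ be the point at distance $t$ on the geodesic ray from $q(u)$ to $\xi(u)$.
This is continuous and equivariant, and so defines a map
$$
\Phi:N'\times[0,\infty)\to M,\qquad \Phi(u,0)=q(u).
$$
Fix a maximal $\frac12$-separated set $\mathcal A\subset\mathfrak a^+$. For $T\geq1$, it has at most $CT^r$ points of norm at most $T+1$.
For a closed set $S\subset M$ and $a\in\mathcal A$, put
$$
B_\sigma(S,a)=\{c\in\F\mid [x_\sigma,c,a]\in S_1\},\quad\text{so that}\quad \nu_{x_\sigma}(B_\sigma(S,a))=P_a1_{S_1}(x_\sigma).
$$
We will use the following observation.
\begin{itemize}
\item[$(*)$] If $B_\sigma$ contains $B_\sigma(S,a)$ for all $a\in\mathcal A$ with $\big||a|-t\big|\leq 1$, then $\Phi(\sigma\times\{t\})$ is disjoint from $S$.
\end{itemize}
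Indeed, let $u\in\wt\sigma$. Then $\Phi(u,t)=[q(u),c,a']$ for some $c\notin B_\sigma$ and some $a'$ of norm $t$.
Choose $a\in\mathcal A$ with $|a-a'|\leq\frac12$.
By (\ref{convex}) and (\ref{small}), the point $\Phi(u,t)$ is within distance $1$ of $[x_\sigma,c,a]$, which is not in $S_1$.

Call $\ga$ {\em sparse} if for every compact set $S\subset M$ there are $C_S,\kappa_S>0$ such that
$$
P_a1_S(x)\leq C_S\,e^{-\kappa_S|a|}\quad\text{for all } x\in X \text{ and } a\in\mathfrak a^+ .
$$

\begin{prop}\label{sparse}
If $\ga$ is sparse, then $\cd\ga\leq n-r$.
\end{prop}

\noindent{\em Proof.} Let $S^i\subset M$ be the closed ball of radius $i\geq1$ about a fixed point.
Since $\mathcal A$ has polynomial growth and $\ga$ is sparse, there are numbers $T_i$ with
$$
\sum_{a\in\mathcal A,\ |a|\geq T_i-1}\ \sup_x P_a1_{(S^i)_1}(x)\leq 2^{-i}p .
$$
Let $B_\sigma$ be the union of the sets $B_\sigma(S^i,a)$ over all $i$ and all $a\in\mathcal A$ with $|a|\geq T_i-1$.
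Then $\nu_{x_\sigma}(B_\sigma)\leq p$, and Proposition \ref{field} applies.
By $(*)$, the condition $\Phi(u,t)\in S^i$ implies that $t<T_i$, and hence that $q(u)$ is within distance $T_i$ of $S^i$.
Therefore $\Phi$ is proper.

Let $A$ be a local system on $M$, pulled back to the other spaces, and let $k\leq r-1$.
The map $q_*:H^{lf}_k(N';A)\to H_k^{lf}(M;A)$ is onto, because $N'$ contains the $k$-skeleton of $N$ and $q$ is a proper homotopy equivalence.
Since $\Phi$ is proper, this map factors through $H_k^{lf}(N'\times[0,\infty);A)$, which is zero.
So $H_k^{lf}(M;A)=0$. By (\ref{duality}), $H^j(\ga;A)=0$ for all $j>n-r$ and all $A$. $\Box$\\

\noindent{\em Proof of Theorem \ref{gap}.}
Let $m(x)$ be the number of elements $\gamma\in\ga$ with $d(x,\gamma x)\leq2$.
The projection to $M$ is at most $m(x)$-to-one on the ball $B(x,1)\subset X$.
Square the inequality (\ref{move}), integrate over $y\in B(x,1)$, and apply (\ref{decay}).
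For every $\ga$ of infinite covolume and every compact $S\subset M$, this gives
\begin{equation}\label{pointwise}
P_a1_S(x)\leq C\,m(x)^{1/2}\,\vol(S_1)^{1/2}\,e^{-\kappa|a|}.
\end{equation}
If the injectivity radius is at least $\varepsilon$, then the balls $B(\gamma x,\varepsilon)$ are disjoint, and so $m(x)$ is bounded.
Hence $\ga$ is sparse, and Proposition \ref{sparse} completes the proof. $\Box$\\

\noindent{\em Proof of Theorem \ref{thin}.} The manifold $M$ has infinite volume.
Suppose first that $\la$ is cocompact, and choose a compact set whose $\la$-translates cover $X$.
Only finitely many elements of $\la$ move a point of this set by less than $1$, and those of infinite order have no fixed points.
So the injectivity radius of $M$ is bounded below, and Theorem \ref{gap} applies.

Suppose now that $\la$ is not cocompact and that $\ga$ is Zariski dense. We show that $\ga$ is sparse.
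Fix a compact set $S\subset M$ and a point $o\in X$, and put $D(x)=d(x,\la o)$. In this proof, constants may depend on $\la$, $\ga$ and $S$.

The number $m(x)$ is at most the number of $\lambda\in\la$ with $d(o,\lambda o)\leq 2D(x)+2$, which is at most exponential in $D(x)$.
By (\ref{pointwise}),
\begin{equation}\label{shallow}
P_a1_S(x)\leq C\,e^{C_1D(x)-\kappa|a|}
\end{equation}
for some $C_1>0$. We will show that also
\begin{equation}\label{deep}
P_a1_S(x)\leq C\,e^{-\theta D(x)}
\end{equation}
for some $\theta>0$. Using (\ref{shallow}) when $D(x)\leq\kappa|a|/(2C_1)$ and (\ref{deep}) otherwise, we then see that $\ga$ is sparse.

By the arithmeticity theorem \cite{ma}, $\la$ is commensurable with $\mathbf G(\Z)$ for a $\Q$-structure $\mathbf G$ on $G$.
By reduction theory (\cite{bo}, \S\S 12--15), for a suitable choice of $o$ every $x\in X$ can be written as
$$
x=\lambda g\,\omega\exp(b)\,o .
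$$
Here $\lambda\in\la$, the element $g$ lies in a fixed finite subset of $\mathbf G(\Q)$,
and $\omega$ lies in a fixed compact subset of a minimal $\Q$-parabolic subgroup.
The vector $b$ lies in the Lie algebra of a maximal $\Q$-split torus of that subgroup, and $\alpha(b)\geq -C$ for all simple $\Q$-roots $\alpha$.
We have $D(x)\leq|b|+C$. The simple roots form a basis of the dual space, so one of them satisfies
$\alpha(b)\geq\theta D(x)-C$, with $\theta>0$ independent of $x$.

Let $U_\alpha$ be the unipotent radical of the standard maximal $\Q$-parabolic subgroup associated with this root.
It is normalized by $\omega$, and each root $\beta$ occurring in it satisfies $\beta(b)\geq\alpha(b)-C$.
So conjugation by $(\omega\exp b)^{-1}$ has norm at most $Ce^{-\theta D(x)}$ on its Lie algebra.
For each of the finitely many pairs $(g,\alpha)$, fix a finite generating set of the lattice $g^{-1}\la g\cap U_\alpha$ of $U_\alpha$.
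Put $U=(\lambda g)U_\alpha(\lambda g)^{-1}$.
It follows that $\la\cap U$ is a lattice in $U$ generated by finitely many elements which move $x$ by at most $Ce^{-\theta D(x)}$.

By a theorem of Benoist and Miquel \cite{bm}, which completes earlier work of Oh,
a Zariski dense discrete subgroup of a simple Lie group of rank at least two is a lattice
if it contains a lattice in the unipotent radical of a proper parabolic subgroup.
Since $\ga$ is not a lattice, $\ga\cap U$ has infinite index in $\la\cap U$.
The corresponding Schreier graph is infinite and connected, so the words of length at most $\ell$ in our generators
represent more than $\ell$ distinct cosets $\ga\lambda'$.
Hence there are elements $\lambda_1,\dots,\lambda_s\in\la$ in distinct cosets, with $d(x,\lambda_ix)\leq1$ and $s\geq e^{\theta D(x)}/C$.

Let $Y\subset X$ be a compact set which projects onto $S_1$. For every $y\in X$,
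$$
\sum_{i=1}^s1_{S_1}(\lambda_iy)\leq\#\{\lambda'\in\la\mid\lambda'y\in Y\}\leq\#\{\lambda'\in\la\mid\lambda'Y\cap Y\neq\emptyset\}\leq C .
$$
Since $P_a$ commutes with $G$, this and (\ref{move}) give
$$
s\,P_a1_S(x)\leq C\sum_{i=1}^sP_a1_{S_1}(\lambda_ix)\leq C .
$$
This proves (\ref{deep}), and the theorem follows from Proposition \ref{sparse}. $\Box$\\

We turn to closed manifolds. Here the skeleton cannot be pushed to infinity, and we stop at a fixed time.
For a simplicial cochain $\gamma$ on $N$, let $|\gamma|$ be the number of simplexes on which it is nonzero.
We denote the coboundary operator by $\delta$; cochains of degree $-1$ are zero.

\begin{prop}\label{expansion}
For every $\varepsilon>0$ there are $\eta,L>0$, depending only on $G$ and $\varepsilon$, with the following property.
Let $M$ be closed, with injectivity radius at least $\varepsilon$, and let $A$ be a local system.
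Let $\gamma\in C^k(N;A)$, where $k\leq r-1$ and $|\gamma|\leq\eta\,\vol(M)$. Then:
\begin{enumerate}
\item $\gamma$ differs by a coboundary from a cochain $\gamma'$ with $|\gamma'|\leq L|\delta\gamma|$.
\item If $\delta\gamma=0$, then $\gamma=\delta\beta$ with $|\beta|\leq L|\gamma|$.
\end{enumerate}
\end{prop}

\noindent{\em Proof.} In this proof $C$ may depend on $G$ and $\varepsilon$.
Let $S\subset M$ be the union of the closed unit balls about the points $x_\tau$ with $\gamma(\tau)\neq0$. Then $\vol(S_2)\leq C|\gamma|$.
For $T\geq1$, let $\mathcal A_T$ be the set of $a\in\mathcal A$ with $\big||a|-T\big|\leq1$, and put
$$
B'_\sigma=\bigcup_{a\in\mathcal A_T}B_\sigma(S,a),\qquad f=\sum_{a\in\mathcal A_T}P_a1_{S_2}.
$$
Call a simplex $\sigma$ of $N'$ {\em bad} if $\nu_{x_\sigma}(B'_\sigma)>p$.
By (\ref{move}), there is a constant $p'>0$, depending only on $G$, such that $f\geq 2p'$ on $B(x_\sigma,1)$ whenever $\sigma$ is bad.

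Let $\bar f$ be the mean value of $f$ on $M$. The operators $P_a$ preserve constants and integrals, so (\ref{decay}) gives
$$
\bar f\leq CT^r\eta,\qquad \|f-\bar f\|_2^2\leq CT^{2r}e^{-2\kappa T}|\gamma| .
$$
The vertices of $N$ are the centers of disjoint balls of volume at least $1/C$, and each lies in at most $C$ simplexes.
So if $\bar f\leq p'$, the number of bad simplexes is at most $CT^{2r}e^{-2\kappa T}|\gamma|$.
Fix $T$ so large that this is at most $|\gamma|/2$, and then fix $\eta$ so small that $\bar f\leq p'$.
Both choices depend only on $G$ and $\varepsilon$.

Apply Proposition \ref{field} with $B_\sigma=\emptyset$ for bad $\sigma$, and $B_\sigma=B'_\sigma$ otherwise.
By $(*)$, the set $\Phi(\sigma\times\{T\})$ misses $S$ unless $\sigma$ is bad.
Follow the homotopy from the inclusion $N'\to N$ to $\pi q$ by the homotopy $\pi\Phi(\cdot,t)$, $0\leq t\leq T$.
Take a cellular approximation relative to the initial map.
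This can be done so that the image of each cell stays in the smallest subcomplex containing its original image.
We obtain a chain map $\varphi$ and a chain homotopy $h$ from $N'$ to $N$, with local coefficients, such that
\begin{equation}\label{homotopy}
\gamma=\varphi^*\gamma+\delta h^*\gamma+h^*\delta\gamma .
\end{equation}

If $\tau$ occurs in $\varphi(\sigma)$, then all the balls belonging to $\tau$ meet $\Phi(\sigma\times\{T\})$.
So $\varphi^*\gamma$ is supported on bad simplexes.
If $\tau$ occurs in $h(\sigma)$, then $x_\tau$ and $x_\sigma$ are within distance $T+2$ in $M$,
and for a given $\tau$ this leaves a bounded number of choices for $\sigma$.
Hence there is $L=L(G,\varepsilon)$ with
\begin{equation}\label{sizes}
|\varphi^*\gamma|\leq\tfrac12|\gamma|,\qquad |h^*\gamma|\leq\tfrac L2|\gamma|,\qquad |h^*\delta\gamma|\leq\tfrac L2|\delta\gamma| .
\end{equation}

For the first assertion, we may assume that $|\gamma|$ is minimal among the cochains which differ from $\gamma$ by a coboundary.
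Then (\ref{homotopy}) and (\ref{sizes}) give $|\gamma|\leq\frac12|\gamma|+\frac L2|\delta\gamma|$, as required.

For the second assertion, note that $\varphi^*\gamma=\gamma-\delta h^*\gamma$ is a cocycle of at most half the size of $\gamma$.
Repeat the construction with this cocycle, and continue. After finitely many steps we reach zero.
The sum $\beta$ of the cochains $h^*\gamma$ from all the steps satisfies $\delta\beta=\gamma$ and
$|\beta|\leq\frac L2(1+\frac12+\cdots)|\gamma|=L|\gamma|$. $\Box$\\

In the next two proofs we use that, for closed $Z\subset M$, the set $q^{-1}(Z)$ meets at most $C\,\vol(Z_1)$ closed simplexes of $N$,
where $C=C(G,\varepsilon)$. This follows from (\ref{small}), by counting disjoint balls as above.\\

\noindent{\em Proof of Theorem \ref{systole}.}
Take a cycle in $Z$ which is nonzero in $H_j(M;A)$.
Its Poincar\'e dual $w$ is a nonzero class of degree $n-j\leq r-1$ which restricts to zero on $M\setminus Z$.
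Then $q^*w$ is nonzero, and it restricts to zero on the subcomplex formed by the closed simplexes disjoint from $q^{-1}(Z)$.
So it is represented by a cocycle $\gamma$ vanishing on this subcomplex, and $|\gamma|\leq C\,\vol(Z_1)$.
Since $\gamma$ is not a coboundary, Proposition \ref{expansion} gives $|\gamma|>\eta\,\vol(M)$. $\Box$

\begin{rem}{\em
For $A=\Z$ or $\Z/2$, every homology class contains a cycle of least mass.
By the monotonicity formula, this mass is at least $\vol(Z_1)/C$, where $Z$ is the support of the cycle.
The above proof uses only that the dual class vanishes outside $Z$.
So the Riemannian systoles of $M$ in dimensions greater than $n-r$ are also bounded below by $c(G,\varepsilon)\,\vol(M)$.}
\end{rem}

\noindent{\em Proof of Theorem \ref{waist}.}
Let $f:M\to\R^r$ be continuous, and let $s$ be the largest number of closed simplexes of $N$ met by one fiber of $fq$.
It suffices to reach a contradiction when $s/\vol(M)$ is smaller than a suitable constant depending on $G$ and $\varepsilon$.
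We use coefficients in $\Z/2$.

By compactness, the preimage under $fq$ of any set of sufficiently small diameter meets at most $s$ closed simplexes.
Let $Y$ be a fixed periodic triangulation of $\R^r$, rescaled so that its mesh is very small.
We identify a simplex $\tau$ of $Y$ with its characteristic cochain.
The number of simplexes in $\delta\tau$ is bounded in terms of $r$.
A simplicial approximation to $fq$ on a subdivision of $N$ induces a cochain map
$$
F:C^*_c(Y)\to C^*(N),
$$
where $C^*_c$ denotes cochains of finite support.
We have $|F(\tau)|\leq s$ for all $\tau$, and $F(\tau)=0$ for $\tau$ outside a bounded set.
If $e$ is the sum of all vertices of $Y$ in a large ball, then $F(e)$ is the constant cochain $1$.

By descending induction on $j=r,\dots,0$, we construct linear maps $H:C^j_c(Y)\to C^{j-1}(N)$ such that, for all $j$-simplexes $\tau$,
\begin{equation}\label{null}
F(\tau)=\delta H(\tau)+H(\delta\tau),\qquad |H(\tau)|\leq L_js ,
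\end{equation}
and $H(\tau)=0$ outside a bounded set. The constants $L_j$ depend only on $L$ and $r$.
Since $s/\vol(M)$ is small, all the cochains below satisfy the hypothesis of Proposition \ref{expansion}.

Let $j=r$. We claim that every $F(\tau)$ is the coboundary of a cochain of size at most $Ls$. This is clear if $\tau$ is far away.
Suppose that $F(\tau)=\delta\beta$ with $|\beta|\leq Ls$, and that $\tau'$ is adjacent to $\tau$ along an $(r-1)$-simplex $\tau''$.
Then $F(\tau')=\delta(\beta+F(\tau''))$, and $\beta+F(\tau'')$ has degree $r-1$ and size at most $(L+1)s$.
By the first part of Proposition \ref{expansion}, it can be replaced by a cochain of size at most $L|F(\tau')|\leq Ls$ with the same coboundary.
Any two $r$-simplexes are joined by a chain of adjacent ones, so the claim follows.
Let $H(\tau)$ be a cochain given by the claim, chosen to be zero when $F(\tau)=0$.

Let $j<r$. The cochain $z=F(\tau)+H(\delta\tau)$ is a cocycle by (\ref{null}) in degree $j+1$, and its size is at most a constant times $s$.
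By the second part of Proposition \ref{expansion}, there is $H(\tau)$ with $\delta H(\tau)=z$ and $|H(\tau)|\leq L|z|$.
This completes the induction.

For $j=0$, equation (\ref{null}) gives $1=F(e)=H(\delta e)$.
If the ball defining $e$ is large enough, then $\delta e$ is supported where $H$ vanishes.
This contradiction proves the theorem. $\Box$

\begin{frem}{\em
Infinite covolume alone does not imply $\cd\ga\leq n-r$.
If $\la\subset G$ is a torsion-free lattice of $\Q$-rank one, then a cusp subgroup of $\la$ acts cocompactly on a horosphere.
It has infinite index and cohomological dimension $n-1=\cd\la$, and so behaves like the Mess subgroups in \cite{ij}.
Theorem \ref{thin} shows that a subgroup of $\la$ with these two properties is never Zariski dense.
We do not know whether $\cd\ga\leq n-r$ for every torsion-free Zariski dense discrete group of infinite covolume.
The remaining case is that of groups which lie in no lattice and whose quotients have arbitrarily small injectivity radius.
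By Proposition \ref{sparse}, it would suffice to prove that they are sparse.}
\end{frem}

\begin{thebibliography}{CMW}

\bibitem[BS1]{bs1} U. Bader, R. Sauer, {\em Higher Kazhdan property and unitary cohomology of arithmetic groups}, preprint, 2023.

\bibitem[BS2]{bs2} U. Bader, R. Sauer, {\em Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, preprint, 2024.

\bibitem[BM]{bm} Y. Benoist, S. Miquel, {\em Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).

\bibitem[Bo]{bo} A. Borel, {\em Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[BoS]{bos} A. Borel, J.-P. Serre, {\em Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem[Br]{br} K. Brown, {\em Buildings}, Springer, 1989.

\bibitem[CFM]{cfm} C. Connell, B. Farb, D. B. McReynolds, {\em A vanishing theorem for the homology of discrete subgroups of $Sp(n,1)$ and $F_4^{-20}$}, J. London Math. Soc. 94 (2016).

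\bibitem[CMW]{cmw} C. Connell, D. B. McReynolds, S. Wang, {\em Homological dimension of discrete subgroups in higher rank simple Lie groups}, preprint, 2025.

\bibitem[Co]{co} M. Cowling, {\em Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in Lecture Notes in Math. 739, Springer, 1979.

\bibitem[DKW]{dkw} D. Dotterrer, T. Kaufman, U. Wagner, {\em On expansion and topological overlap}, Geom. Dedicata 195 (2018).

\bibitem[Eb]{eb} P. Eberlein, {\em Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem[EK]{ek} S. Evra, T. Kaufman, {\em Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. 37 (2024).

\bibitem[FL]{fl} M. Fr\c{a}czyk, B. Lowe, {\em Minimal submanifolds and waists of locally symmetric spaces}, preprint, 2024.

\bibitem[Gr]{gr} M. Gromov, {\em Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).

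\bibitem[IJ]{ij} N. Ivanov, L. Ji, {\em Infinite topology of curve complexes and non-Poincar\'e duality of Teichm\"uller modular groups}, Enseign. Math. 54 (2008).

\bibitem[Ka]{ka} M. Kapovich, {\em Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).

\bibitem[KKL]{kkl} T. Kaufman, D. Kazhdan, A. Lubotzky, {\em Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem[LY]{ly} E. Leuzinger, R. Young, {\em Filling functions of arithmetic groups}, Ann. of Math. 193 (2021).

\bibitem[LMM]{lmm} A. Lubotzky, R. Meshulam, S. Mozes, {\em Expansion of building-like complexes}, Groups Geom. Dyn. 10 (2016).

\bibitem[Ma]{ma} G. Margulis, {\em Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Oh]{oh} H. Oh, {\em Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

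\bibitem[St]{st} R. Strebel, {\em A remark on subgroups of infinite index in Poincar\'e duality groups}, Comment. Math. Helv. 52 (1977).

\end{thebibliography}

\end{document}
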